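\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{remark}
\newtheorem*{org}{Organization}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\turn}{turn}

\begin{document}

\title[Total turn of quasigeodesics]{Total turn of quasigeodesics in Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasigeodesic of finite length in a finite-dimensional Alexandrov space has finite total turn.
This answers a question of Petrunin.
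The bound depends only on the dimension, the length, and lower bounds for curvature and volume.
For shortest paths of extremal subsets, no volume bound is needed.
In particular, the total curvature of a shortest path on a convex hypersurface in $\mathbb R^n$ is bounded in terms of $n$ alone, which extends a theorem of Lebedeva and Petrunin from $n=3$ to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In an Alexandrov space, a geodesic need not be extendable, and a limit of geodesics need not be a geodesic.
Quasigeodesics form a larger class of curves which is free of both defects.
On surfaces they go back to Alexandrov and are defined by conditions on their turn (see \cite{AB}).
In higher dimensions, Perelman and Petrunin \cite{PP1}, \cite{PP2} defined them by a concavity property of distance functions, which makes no reference to turn.
Basic examples are billiard trajectories in convex bodies and intrinsic shortest paths of extremal subsets, such as the boundary.
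The purpose of this paper is to bound the turn of quasigeodesics in every dimension.

Let us make this precise.
Given a curve $\gamma$ and parameters $t_0<\dots<t_N$ such that consecutive points $x_i=\gamma(t_i)$ are distinct, join consecutive points by shortest paths.
The \textit{turn} of this inscribed broken geodesic is
\[\sum_{i=1}^{N-1}(\pi-\angle x_{i-1}x_ix_{i+1}).\]
The \textit{total turn} $\turn(\gamma)$ is the supremum of the turns of all inscribed broken geodesics.
For curves in $\mathbb R^n$, it is the usual total curvature.

In \cite{Pet2}, Petrunin asked whether every finite quasigeodesic has bounded variation of turn, or can be approximated by broken geodesics with bounded turn.
His companion questions, on infinite geodesics and on the Liouville theorem, were settled by Kapovitch, Lytchak and Petrunin \cite{KLP} and Bru\`e, Mondino and Semola \cite{BMS}.
Our first result answers the question on turn.

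\begin{thm}\label{thm:main}
Let $M$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$, and let $\gamma$ be a quasigeodesic of length $\le1$ starting at $p\in M$.
If $\vol_nB(p,1)\ge v>0$, then
\[\turn(\gamma)\le C(n,v).\]
In particular, in any finite-dimensional Alexandrov space, a quasigeodesic defined on a compact interval has finite total turn and is a uniform limit of broken geodesics with uniformly bounded turns.
\end{thm}

The dependence on $v$ cannot be removed.
Indeed, a billiard trajectory of length $1$ in the strip $\mathbb R\times[0,\varepsilon]$ which meets the sides at angle $\pi/4$ has total turn of order $1/\varepsilon$.
Our second result says that shortest paths of extremal subsets never behave in this way, however collapsed the space is.

\begin{thm}\label{thm:ext}
Let $M$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$, and let $\gamma$ be a shortest path of length $\le1$ in the intrinsic metric of an extremal subset of $M$.
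Then,
\[\turn(\gamma)\le C(n).\]
If $M$ has nonnegative curvature, the same bound holds for any length.
\end{thm}

Taking for $M$ a closed convex subset of $\mathbb R^n$ with nonempty interior, we obtain

\begin{cor}\label{cor:conv}
The total curvature of a shortest path on a convex hypersurface in $\mathbb R^n$ is at most $C(n)$.
\end{cor}

Liberman's lemma \cite{Li} gives a bound which depends on the ratio of the diameter to the inradius of the convex body.
The existence of a universal bound in $\mathbb R^3$ was asked by D.~Burago, and also in \cite{AHSV}, \cite{Pa} and \cite{BKZ}.
It was proved by Lebedeva and Petrunin \cite{LP}.
Their argument integrates the Gauss curvature over regions cut out by the curve, and so is specific to surfaces.
We are not aware of an earlier bound independent of the hypersurface for any $n\ge4$.
Unlike the constant in \cite{LP}, our constants are not explicit.

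Our starting point is an argument of Fujioka \cite[3.12, 3.16]{F2}.
He observes a shortest path of an extremal subset through the distance functions from the points of a strainer.
Since the path is a quasigeodesic, its angles with the directions to these points are almost constant.
If the strainer cannot be enlarged, these angles determine the direction of the path, and hence the path makes a small angle with its chord.
This applies near strained points, and the error is small but not summable over a subdivision.

To get a summable error, we replace strainers by systems of reference points on the quasigeodesic itself, which we call frames.
The angles to the points of a frame have bounded variation, and they pay for every turn that they detect.
A turn that is not detected produces a larger frame, and the size of a frame is bounded in terms of $n$.
The only obstruction to this induction is a subarc which loses distance at a constant rate, as in the strip above (Theorem \ref{thm:turn}).
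We exclude such subarcs by a volume estimate for Theorem \ref{thm:main}, and by constructing a shortcut for Theorem \ref{thm:ext}.
The idea of deducing bounded variation from monotonicity and a packing bound for directions is also found in the theory of self-contracted curves (\cite{ST}, \cite{Z}, \cite{LOZ}), which served as a model, although we use none of its results.

\begin{org}
In \S\ref{sec:pre}, we fix notation and state the known results that we use.
In \S\ref{sec:bas}, we introduce the deviation of a quasigeodesic from its chords and prove a subdivision property for it.
In \S\ref{sec:turn}, we define frames and bound the total turn of a quasigeodesic without steady subarcs.
In \S\ref{sec:appl}, we deduce Theorems \ref{thm:main} and \ref{thm:ext}.
\end{org}

\section{Preliminaries}\label{sec:pre}

\subsection{Alexandrov spaces}\label{sec:alex}

Our general references are \cite{BGP}, \cite{BBI} and \cite{AKP}.

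Throughout, $M$ is an $n$-dimensional Alexandrov space with curvature $\ge-1$.
We assume $n\ge2$, since the theorems are trivial for $n=1$.
The letter $C$ without arguments stands for positive constants depending at most on $n$.
We write $\Sigma_p$ and $T_p$ for the space of directions and the tangent cone at $p$, and regard $\Sigma_p$ as the unit sphere of $T_p$.
For $a\neq p$, we write $A'_p\subset\Sigma_p$ for the set of directions of all shortest paths from $p$ to $a$.
The $k$-dimensional Hausdorff measure is denoted by $\vol_k$.

Comparison angles $\tilde\angle$ in $M$ are taken in the hyperbolic plane.
They do not exceed the corresponding angles, and they satisfy
\begin{equation}\label{eq:four}
\tilde\angle qpr+\tilde\angle rps+\tilde\angle spq\le2\pi.
\end{equation}
For hyperbolic triangles with sides $\le3$, the half-angle formulas give
\begin{gather}
|qp|+|pr|-|qr|\asymp(\pi-\tilde\angle qpr)^2\min\{|pq|,|pr|\},\label{eq:obt}\\
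|qr|^2-(|pq|-|pr|)^2\asymp(\tilde\angle qpr)^2|pq||pr|,\label{eq:acu}
\end{gather}
where $\asymp$ means that each side is at most an absolute constant times the other.
In particular,
\begin{equation}\label{eq:hinge}
|qr|\le|pq|-|pr|+C(\tilde\angle qpr)^2|pr|\quad\text{if}\quad|pr|\le\tfrac23|pq|.
\end{equation}
We also need a standard property of strainers.
Suppose that $\tilde\angle xqy\ge\pi-\alpha$ and $R\le|qx|,|qy|\le1$.
Then, for $|qa|\le R/2$,
\begin{equation}\label{eq:str}
|xa|+|ay|\le|xq|+|qy|+\alpha|qa|+C|qa|^2/R.
\end{equation}
This follows from the cosine formula, since \eqref{eq:four} gives $\cos\tilde\angle xqa+\cos\tilde\angle yqa\ge-\alpha$.

The next estimate is a version of \cite[8.2]{BGP}.

\begin{lem}\label{lem:shell}
Let $\xi\in\Sigma_p$ and $0<w\le D\le3\beta$.
If $Z\subset\Sigma_p$ satisfies $\diam Z\le D$ and $\beta\le\angle(\xi,\zeta)\le\beta+w$ for all $\zeta\in Z$, then $\vol_{n-1}Z\le CwD^{n-2}$.
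\end{lem}

\begin{proof}
For each integer $0\le j\le D/(12w)$, move every point of $Z$ along a shortest path to $\xi$ so that its distance from $\xi$ is multiplied by $1-2jw/\beta\ge1/2$.
By comparison, mutual distances shrink by a factor of at most $2$.
Hence the image has measure $\ge2^{1-n}\vol_{n-1}Z$.
These images lie in the disjoint shells $\{\beta-2jw\le\angle(\xi,\cdot)\le\beta-2jw+w\}$ and in one ball of radius $2D$.
This ball has volume $\le CD^{n-1}$.
\end{proof}

Suppose that the distances from $p$ to the points of $B\subset\bar B(p,\ell)\setminus\{p\}$, where $\ell\le1$, lie in an interval of length $h$, and that the directions to them lie in $Z$.
Since the logarithm map into the hyperbolic cone over $\Sigma_p$ does not decrease distances,
\begin{equation}\label{eq:log}
\vol_nB\le Ch\ell^{n-1}\vol_{n-1}Z.
\end{equation}

\subsection{Quasigeodesics}\label{sec:qg}

See \cite{PP2} and \cite[\S5]{Pet2} for the following.

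A unit speed curve $\gamma$ in $M$ is a \textit{quasigeodesic} if, for every $a\in M$, the function $\rho(t)=|a\gamma(t)|$ satisfies
\begin{equation}\label{eq:qg}
(\cosh\rho)''\le\cosh\rho
\end{equation}
in the sense of distributions.
The notion does not depend on the choice of the lower curvature bound.
It is preserved by reversing the parameter, and shortest paths of $M$ are quasigeodesics.
A quasigeodesic has unique right and left directions $\gamma^\pm(t)\in\Sigma_{\gamma(t)}$.
If $\gamma(t)\neq a$, the right derivative of $\rho$ is $\rho^+(t)=-\cos\angle(\gamma^+(t),A'_{\gamma(t)})$.

\subsection{Extremal subsets}\label{sec:ext}

See \cite{PP1} and \cite[\S4]{Pet2} for the following.

A closed subset $E\subset M$ is \textit{extremal} if, for every $b\in M$, the gradient curves of $\dist_b$ starting in $E\setminus\{b\}$ stay in $E$.
The boundary of $M$ is extremal.
We write $|xy|_E$ for the intrinsic distance in $E$.

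\begin{thm}[Generalized Liberman theorem {\cite[5.3]{PP1}}, {\cite[1.1]{Pet1}}]\label{thm:lib}
Shortest paths in the intrinsic metric of $E$ are quasigeodesics of $M$.
\end{thm}

By a theorem of Fujioka \cite[6.6]{F1}, the intersection of $E$ with a unit ball of $M$ contains at most $C$ points with mutual intrinsic distances $\ge1$.
No volume bound is required here.
We use it in the following form.

\begin{lem}\label{lem:diam}
If $x,y\in E$ are joined by a rectifiable curve in $E\cap B(p,r)$, where $r\le1$, then $|xy|_E\le Cr$.
\end{lem}

\begin{proof}
By rescaling, assume $r=1$.
The function $|x\cdot|_E$ is continuous along the curve, so it takes every integer value in $[0,|xy|_E]$.
Points with different integer values have intrinsic distance $\ge1$.
\end{proof}

\subsubsection{Radial curves}\label{sec:rad}

See \cite[3.3]{PP2} or \cite[Chap.\ 16]{AKP} for the following.

Fix $b\in M$.
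For $x\neq b$, the \textit{radial curve} $r\mapsto R(x,r)$, $r\ge|bx|$, is a $1$-Lipschitz reparametrization of the gradient curve of $\dist_b$ starting at $x=R(x,|bx|)$.
Thus it stays in $E$ if $x\in E$.

\begin{thm}[Radial comparison]\label{thm:rad}
The distance between $R(x,r)$ and $R(y,r')$ is at most the third side of the hyperbolic triangle in which sides $r$ and $r'$ enclose the angle $\tilde\angle xby$.
\end{thm}

Let $x(u)$ be a Lipschitz curve in $M\setminus\{b\}$ defined on a compact interval, put $\rho(u)=|bx(u)|$, and let $r(u)\ge\rho(u)$ be a Lipschitz function.
By Theorem \ref{thm:rad}, the curve $R(x(u),r(u))$ is Lipschitz, and almost everywhere the square of its speed is at most
\begin{equation}\label{eq:speed}
(r')^2+\frac{\sinh^2r}{\sinh^2\rho}\left(|x'|^2-(\rho')^2\right).
\end{equation}

\section{Basic estimates}\label{sec:bas}

In this section, we measure how far a quasigeodesic deviates from its chords.
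We show that, in the absence of steady subarcs, a bounded number of cuts reduces the deviation by any given factor.

Let $\gamma:[0,L]\to M$ be a quasigeodesic with $L\le1$.
For $a\in M$ and $\rho(t)=|a\gamma(t)|$, define $\sigma_a(t)\in[0,2]$ by
\[\rho^+(t)=-1+\tfrac12\sigma_a(t)^2.\]
If $\gamma(t)\neq a$, this is the distance in $T_{\gamma(t)}$ from $\gamma^+(t)$ to $A'_{\gamma(t)}$.
Put
\[\Delta(s,t):=|s-t|-|\gamma(s)\gamma(t)|\ge0.\]
This quantity does not decrease when the interval between $s$ and $t$ is enlarged.
For $s<t$ and any $a$, we have
\begin{equation}\label{eq:int}
\frac12\int_s^t\sigma_a^2=(t-s)-|a\gamma(s)|+|a\gamma(t)|\ge\Delta(s,t),
\end{equation}
with equality if $a=\gamma(t)$.

\begin{lem}\label{lem:mon}
If $\rho>0$ on $[s,t]$, then $\sigma_a$ is right continuous there and
\[\sigma_a(t)\le\sigma_a(s)\exp\int_s^t\coth\rho.\]
\end{lem}

\begin{proof}
By \eqref{eq:qg}, $\rho$ is semiconcave and $\rho''\le(1-(\rho')^2)\coth\rho$.
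Thus $w=1+\rho^+=\sigma_a^2/2$ is right continuous and satisfies $w'\le w(2-w)\coth\rho\le2w\coth\rho$.
\end{proof}

We always combine this with the inequality $\coth\rho\le3/(2r)$, valid for $\rho\ge r$ and $0<r\le1$.
For instance, if $\rho\ge r$ on $[t-h,t+h]$, then
\begin{equation}\label{eq:sand}
\frac{e^{-3h/r}}h\int_t^{t+h}\sigma_a^2\le\sigma_a(t)^2\le\frac{e^{3h/r}}h\int_{t-h}^t\sigma_a^2.
\end{equation}

\begin{dfn}\label{dfn:dev}
For $u<\tau$, put $\sigma(u,\tau):=\sigma_{\gamma(\tau)}(u)$.
For $u>\tau$, define $\sigma(u,\tau)$ in the same way using the reversed curve.
The \textit{deviation} of an interval $I\subset[0,L]$ is
\[\theta(I):=\sup\{\sigma(u,\tau)\mid u,\tau\in I,\ u\neq\tau\}\in[0,2].\]
The deviation of a point is $0$.
\end{dfn}

By \eqref{eq:int}, $\theta(I)^2/2$ is the best Lipschitz constant of $\Delta$ on $I\times I$ in each variable.
In particular, $\theta(\bar I)=\theta(I)$.
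Every statement below has a mirror version, obtained by reversing $\gamma$, which we use without further comment.

\begin{lem}\label{lem:point}
If $u<\tau$ and $0<x\le\min\{u,\tau-u\}$, then
\[\sigma(u,\tau)^2\le C\,\Delta(u-x,\tau)/x.\]
\end{lem}

\begin{proof}
If $\Delta(u-x,\tau)\ge(\tau-u)/2$, this follows from $\sigma\le2$.
Otherwise $|\gamma(u')\gamma(\tau)|\ge(\tau-u)/2$ for all $u'\in[u-x,u]$.
Lemma \ref{lem:mon} then gives $\sigma(u,\tau)\le e^3\sigma(u',\tau)$.
Square this, integrate in $u'$, and use the equality case of \eqref{eq:int}.
\end{proof}

\begin{dfn}\label{dfn:steady}
Let $0<\delta<1$ and let $J$ be an interval of length $|J|>0$.
The subarc $\gamma|_J$ is \textit{$\delta$-steady} if there is a number $0<c\le1$, called its \textit{rate}, such that
\[\bigl|\Delta(s,t)-c|s-t|\bigr|\le\delta c|J|\quad\text{for all }s,t\in J.\]
\end{dfn}

The rate may be arbitrarily small, but it must be positive.
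A shortest path of $M$ is not steady, while a billiard trajectory with many reflections in a strip is steady, whatever its slope.

\begin{prop}\label{prop:cut}
Suppose that $\gamma$ has no $\delta$-steady subarc, and let $\varepsilon>0$.
Then, every interval $I\subset[0,L]$ can be cut at no more than $N(n,\delta,\varepsilon)$ points into intervals of deviation $\le\varepsilon\theta(I)$.
\end{prop}

As in Gromov's lemma on critical points \cite{G}, the proof compares directions to points at very different distances from a base point.

\begin{proof}
We may assume that $I$ is closed and $\lambda:=\theta(I)>0$.
Call $[s,t]\subset I$ \textit{bad} if $\max\{\sigma(s,t),\sigma(t,s)\}>\varepsilon\lambda$.
It suffices to bound the number of pairwise disjoint bad intervals.
Indeed, let $u_0=\min I$ and let $u_{i+1}$ be the largest $u\in I$ with $\theta([u_i,u])\le\varepsilon\lambda$.
Then $(u_i,u)$ contains a bad interval for every $u\in I$ with $u>u_{i+1}$.
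Hence $u_{i+1}>u_i$ until $\max I$ is reached, since otherwise there would be infinitely many disjoint bad intervals.
Moreover, each of $(u_0,u_2),(u_2,u_4),\dots$ contains a bad interval.

Suppose that there is no bound depending only on $n$, $\delta$ and $\varepsilon$.
Fix a large multiple $m$ of $4$, and take $M$, $\gamma$ and $I$ with a very large number of disjoint bad intervals.

First, we select three of them.
Choose a point in each bad interval.
Bisect the smallest interval containing these points, keep a half containing at least half of them, and repeat.
This yields a point whose distances to the others occupy as many dyadic scales as we wish.
After translating and possibly reversing the parameter, this point is $0$, and there is a long sequence of chosen points $0<x_1<x_2<\cdots$ with $4m^3x_i\le x_{i+1}$.
Keeping every third of the corresponding intervals, and discarding the last, we get a long sequence of bad intervals $[s_j,t_j]$ such that
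\[s_j>0,\qquad\tau_j:=4t_j\in I,\qquad m^3\tau_j\le s_{j+1}.\]
Put $b:=\gamma(0)$ and $f(t):=\Delta(0,t)/t\in[0,\lambda^2/2]$.
Let $\xi(t)$ be a direction from $b$ to $\gamma(t)$ at distance $\sigma(0,t)\le\lambda$ from $\gamma^+(0)$ in $T_b$; if $\gamma(t)=b$, put $\xi(t):=\gamma^+(0)$.
A ball of radius $\lambda$ in $T_b$ is covered by $Cm^n$ sets of diameter $\le\lambda/m$.
By the pigeonhole principle, three of our intervals, which we renumber $1,2,3$ in increasing order, satisfy
\begin{equation}\label{eq:pig}
|f(r\tau_i)-f(r\tau_j)|\le\lambda^2/m,\qquad|\xi(r\tau_i)\xi(r\tau_j)|\le\lambda/m
\end{equation}
for all $i,j\in\{1,2,3\}$ and $r\in G:=\{1/m,2/m,\dots,1\}$.

Now let $m\to\infty$; all the objects above, including $\lambda$, depend on $m$.
Put $c:=\min_{r\in G}f(r\tau_3)\le1$.
If $c\to1$ along a subsequence, then $\gamma|_{[0,\tau_3]}$ has diameter $o(\tau_3)$ and is $\delta$-steady with rate $1$.
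Hence $1-c$ has a positive lower bound for large $m$.
The constants in $O(\cdot)$ below depend only on this bound.

Next, we show that $\Delta$ is almost linear on $[0,\tau_3]$.
Let $r\in G$ satisfy
\begin{equation}\label{eq:r}
f(r\tau_3)\le c+O(\lambda^2/m),
\end{equation}
and put $a:=\gamma(r\tau_3)$ and $x:=\gamma(r\tau_1)$.
For large $m$, we have $x\neq b$ and $|a\gamma(t)|\ge m\tau_2$ on $[0,\tau_2]$.
By \eqref{eq:pig}, $\tilde\angle abx=O(\lambda/m)$.
Thus \eqref{eq:hinge}, \eqref{eq:int} and \eqref{eq:pig} show that the mean of $\sigma_a^2/2$ over $[0,r\tau_1]$ is at most $c+O(\lambda^2/m)$.
By Lemma \ref{lem:mon},
\begin{equation}\label{eq:far}
\tfrac12\sigma_a^2\le c+O(\lambda^2/m)\quad\text{on }[\tau_1,\tau_2].
\end{equation}
Since $\sigma_a\le\lambda$ on $[0,\tau_1]$, integration gives
\begin{equation}\label{eq:far2}
\Delta(0,t)\le t-|ab|+|a\gamma(t)|\le\bigl(c+O(\lambda^2/m)\bigr)t\quad\text{for }\tau_2/m\le t\le\tau_2.
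\end{equation}
Apply this first to an $r$ at which the minimum $c$ is attained.
Together with \eqref{eq:pig}, it shows that $f(r\tau_j)=c+O(\lambda^2/m)$ for all $r\in G$ and all $j$.
Consequently, \eqref{eq:r}, \eqref{eq:far} and \eqref{eq:far2} hold for every $r\in G$.

Put $y:=\gamma(\tau_2)$.
By \eqref{eq:far2}, each $a=\gamma(r\tau_3)$ satisfies $|by|+|ya|-|ba|=O(\lambda^2\tau_2/m)$.
Hence $\tilde\angle bya\ge\pi-O(\lambda/\sqrt m)$ by \eqref{eq:obt}.
For a second point $a'=\gamma(r'\tau_3)$ with $r'\in G$, we obtain, using \eqref{eq:four},
\[\tilde\angle aya'=O(\lambda/\sqrt m),\qquad|ya|-|ya'|=\bigl((1-c)(r-r')+O(\lambda^2/m)\bigr)\tau_3.\]
If $|r-r'|\ge1/\sqrt m$, then \eqref{eq:acu} yields
\begin{equation}\label{eq:lin}
\Delta(s,t)=c|s-t|+O(\lambda^2\tau_3/\sqrt m)
\end{equation}
for $s=r\tau_3$ and $t=r'\tau_3$.
If $|r-r'|<1/\sqrt m$, then \eqref{eq:lin} holds because both $\Delta(s,t)$ and $c|s-t|$ are at most $\lambda^2|s-t|/2$.
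Since $\Delta$ is $\lambda^2/2$-Lipschitz in each variable, \eqref{eq:lin} extends to all $s,t\in[0,\tau_3]$.
As $\gamma|_{[0,\tau_3]}$ is not $\delta$-steady, it follows that $c=o(\lambda^2)$.

Finally, we show that $[s,t]:=[s_3,t_3]$ is not bad.
Let $r\in\{1/4,1\}$.
By \eqref{eq:far}, $\sigma(\tau_2,r\tau_3)=o(\lambda)$.
By \eqref{eq:lin}, $|\gamma(u)\gamma(r\tau_3)|\ge r\tau_3/4$ for $0\le u\le r\tau_3/2$.
Therefore, Lemma \ref{lem:mon} gives
\begin{equation}\label{eq:small}
\sigma(u,r\tau_3)=o(\lambda)\quad\text{uniformly for }\tau_2\le u\le r\tau_3/2.
\end{equation}
Taking $r=1$ and using \eqref{eq:int}, we get $\Delta(u,u')=o(\lambda^2)|u-u'|$ uniformly on $[s/2,2t]$.
The mirror version of Lemma \ref{lem:point} with $x=t-s$ now gives $\sigma(t,s)=o(\lambda)$.
If $t\le2s$, Lemma \ref{lem:point} with $x=(t-s)/2$ gives $\sigma(s,t)=o(\lambda)$.
If $t>2s$, the same conclusion is the case $r=1/4$ of \eqref{eq:small}.
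This is a contradiction.
\end{proof}

\section{Frames and total turn}\label{sec:turn}

In this section, we prove the following criterion, from which both main theorems will be derived.

\begin{thm}\label{thm:turn}
Let $\gamma$ be a quasigeodesic of length $\le1$ in $M$ without $\delta$-steady subarcs.
Then, $\turn(\gamma)\le C(n,\delta)$.
\end{thm}

For an interval $I$, put
\[\Theta(I):=\sup\sum_i\theta(J_i),\]
where the supremum is over finite families of disjoint open intervals $J_i\subset I$.
Note that $\Theta(I)$ is the supremum of $\Theta(I')$ over compact intervals $I'$ in the interior of $I$.
If $I$ is cut at $N$ points into $I_0,\dots,I_N$, then
\begin{equation}\label{eq:add}
\Theta(I)\le\sum_{i=0}^N\Theta(I_i)+N\theta(I).
\end{equation}

Until the end of the proof of Proposition \ref{prop:ind}, we assume that $\gamma:[0,L]\to M$ is as in Theorem \ref{thm:turn} and that $\theta([0,L])\le1$.
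Then $|\gamma(s)\gamma(t)|\ge|s-t|/2$.
Hence Lemma \ref{lem:mon} gives
\begin{equation}\label{eq:mon}
\sigma(u,\tau)\ge\left(\frac{|\tau-u'|}{|\tau-u|}\right)^3\sigma(u',\tau)\quad\text{if $u'$ lies between $u$ and $\tau$.}
\end{equation}
For an open interval $I$ and $\tau\notin\bar I$, the function $\sigma(\cdot,\tau)$ thus has bounded variation on $I$.
We define a finite Borel measure on $I$ by
\[\mu_\tau:=|d\sigma(\cdot,\tau)|+\frac{\sigma(u,\tau)}{|\tau-u|}\,du.\]
By \eqref{eq:mon}, the positive variation of $\sigma(\cdot,\tau)$ in the direction of $\tau$ is at most three times the second term.
The negative variation exceeds the positive one by at most $\sup_I\sigma(\cdot,\tau)$.
Therefore,
\begin{equation}\label{eq:mass}
\mu_\tau(I)\le8\sup_I\sigma(\cdot,\tau)\quad\text{if}\quad\dist(\tau,I)\ge|I|.
\end{equation}

\begin{dfn}\label{dfn:frame}
Let $I$ be a nonempty open interval.
A finite set $S\subset[0,L]\setminus\bar I$ is a \textit{frame} on $I$ if the following hold whenever $u\in I$, the elements $\tau,\tau'\in S$ are distinct, and $\tau'$ lies between $u$ and $\tau$:
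\begin{enumerate}
\item $0<\sigma(u,\tau')\le\sigma(u,\tau)$;
\item in $T_{\gamma(u)}$, any direction to $\gamma(\tau)$ and any direction to $\gamma(\tau')$ are at distance at least $\sigma(u,\tau)-\frac12\sigma(u,\tau')$.
\end{enumerate}
We put $\mu_S:=\sum_{\tau\in S}\mu_\tau$.
\end{dfn}

Like a strainer, a frame cannot be large.

\begin{lem}\label{lem:size}
A frame has at most $k(n)$ elements.
\end{lem}

\begin{proof}
It suffices to count the elements to the right of $I$.
Fix $u\in I$, and for each such $\tau$ let $\zeta_\tau$ be a direction to $\gamma(\tau)$ nearest to $\gamma^+(u)$.
For $\tau'<\tau$, put $A=\sigma(u,\tau)$ and $B=\sigma(u,\tau')\le A$.
The Euclidean comparison angle at $\gamma^+(u)$ between $\zeta_\tau$ and $\zeta_{\tau'}$ has cosine at most
\[\frac{A^2+B^2-(A-B/2)^2}{2AB}\le\frac78.\]
Since $T_{\gamma(u)}$ is $n$-dimensional and nonnegatively curved, the number of such points is bounded in terms of $n$.
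\end{proof}

The next lemma is the source of new elements of a frame.

\begin{lem}\label{lem:sep}
Let $u<\tau'<\tau$ and put
\[\sigma:=\sigma(u,\tau),\qquad m:=\mu_\tau((u,\tau')),\qquad\Lambda:=\theta([u,\tau']).\]
If $\sigma>0$, then in $T_{\gamma(u)}$ any direction to $\gamma(\tau)$ and any direction to $\gamma(\tau')$ are at distance at least $\sigma-13m-2\Lambda^2/\sigma$.
\end{lem}

\begin{proof}
We may assume that this number is positive; in particular, $m<\sigma/13$.
Put $p=\gamma(u)$, $y=\gamma(\tau')$, $a=\gamma(\tau)$ and $\ell=\tau'-u$.
On $[u,\tau')$ we have $\sigma(\cdot,\tau)\ge\sigma-m\ge\sigma/2$.
Hence the second term of $\mu_\tau$ gives $\ell/(\tau-u)\le2m/\sigma<1/4$, and \eqref{eq:int} gives
\[\ell-|ap|+|ay|\ge\tfrac12(\sigma-m)^2\ell.\]
Take any shortest path from $p$ to $y$, and let $\phi$ be the distance in $T_p$ from its direction to $A'_p$.
This path stays at distance $\ge(\tau-u)/4$ from $a$.
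Thus the integral of $\coth|a\cdot|$ along it is at most $6\ell/(\tau-u)\le X:=12m/\sigma$.
Applying Lemma \ref{lem:mon} and \eqref{eq:int} to this path, we get
\[|py|-|ap|+|ay|\le\tfrac12\phi^2e^{2X}\ell.\]
Since $\ell-|py|\le\Lambda^2\ell/2$, it follows that $\phi^2e^{2X}\ge(\sigma-m)^2-\Lambda^2$.
Therefore,
\[\phi\ge(1-X)\left(\sigma-m-2\Lambda^2/\sigma\right)\ge\sigma-13m-2\Lambda^2/\sigma.\qedhere\]
\end{proof}

From now on, let $c_0:=6^{-4}$ and $\eta:=c_0/60$.

\begin{prop}\label{prop:ind}
For each $k\ge0$, there is $K_k=K_k(n,\delta)$ with the following property.
Let $S$ be a frame on $I$ with $k$ elements, and let $\lambda>0$ satisfy
\begin{equation}\label{eq:adm}
\theta(I)\le2\lambda,\qquad\mu_S(I)\le17\lambda,\qquad\sigma(u,\tau)\ge c_0\lambda\quad(u\in I,\ \tau\in S).
\end{equation}
Then, $\Theta(I)\le K_k\lambda$.
\end{prop}

\begin{proof}
We use downward induction on $k$.
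For $k>k(n)$, the statement is vacuous by Lemma \ref{lem:size}.
Assume that $K_{k+1}$ has been found, and put $K:=2K_{k+1}+2$ and $\mu:=\mu_S$.

Let $\lambda_0:=\eta c_0\lambda$.
By Proposition \ref{prop:cut} and \eqref{eq:add}, we may replace $I$ by a subinterval with $\theta(I)\le\lambda_0$.
Thus,
\begin{equation}\label{eq:red}
\theta(I)\le\lambda_0\le\eta\,\sigma(u,\tau)\quad(u\in I,\ \tau\in S).
\end{equation}

Put $\lambda_j:=2^{-j}\lambda_0$.
A closed interval $W=[s,t]\subset I$ is called a \textit{hidden turn of level $j$} if
\[\max\{\sigma(s,t),\sigma(t,s)\}>\lambda_j\quad\text{and}\quad\mu(W)\le\eta\lambda_j.\]
We construct sets $I=U_0\supset U_1\supset\cdots$, each a finite union of open intervals, such that $U_j$ contains no hidden turn of level $j$.
For $j=0$, this holds by \eqref{eq:red}.

Let $j\ge1$, suppose that $U_{j-1}$ has been constructed, and fix a component $F$ of it.
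Since $F$ contains no hidden turn of level $j-1$, every open interval $H\subset F$ satisfies
\begin{equation}\label{eq:free}
\mu(H)\le2\eta\lambda_j\quad\Longrightarrow\quad\theta(\bar H)\le2\lambda_j.
\end{equation}

\begin{clm}\label{clm:good}
Let $V\subset H\subset F$ be nonempty open intervals with $\mu(H)\le2\eta\lambda_j$.
Suppose that $\tau'\in\bar H$ satisfies $\dist(\tau',V)\ge|V|$ and $\sigma(\cdot,\tau')\ge c_0\lambda_j$ on $V$.
Then, $\Theta(V)\le K_{k+1}\lambda_j$.
\end{clm}

\begin{proof}
Since $\tau'\in\bar I$, the set $S':=S\cup\{\tau'\}$ has $k+1$ elements.
We check that it is a frame on $V$.
Let $u\in V$ and let $\tau\in S$ lie on the same side of $V$ as $\tau'$.
Then $\tau'$ lies between $u$ and $\tau$.
By \eqref{eq:free} and \eqref{eq:red},
\[0<\sigma(u,\tau')\le2\lambda_j\le\lambda_0\le\eta\,\sigma(u,\tau).\]
In Lemma \ref{lem:sep}, we have $m\le2\eta\lambda_j$ and $\Lambda\le2\lambda_j\le\eta\sigma$.
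Hence
\[13m+2\Lambda^2/\sigma\le30\eta\lambda_j=\tfrac12c_0\lambda_j\le\tfrac12\sigma(u,\tau').\]
Thus $S'$ is a frame on $V$.
By \eqref{eq:mass}, $\mu_{S'}(V)\le2\eta\lambda_j+16\lambda_j\le17\lambda_j$.
The other inequalities in \eqref{eq:adm} for $(V,S',\lambda_j)$ follow from \eqref{eq:free}, \eqref{eq:red} and the assumption on $\tau'$.
The induction hypothesis now applies.
\end{proof}

A closed interval $B\subset\bar F$ is called a \textit{block} if $\Theta(B)\le K\lambda_j$ and, in addition, either $B$ contains an endpoint of $F$ or $\mu(B)\ge\eta\lambda_j/2$.

\begin{clm}\label{clm:block}
Every hidden turn $[s,t]\subset F$ of level $j$ meets a block.
\end{clm}

\begin{proof}
By symmetry, assume $\sigma(s,t)>\lambda_j$, and put $\ell:=t-s$.
Let $\ell_->0$ be the largest number such that $(s-\ell_-,s)$ lies in $F$ and has $\mu$-measure $\le\eta\lambda_j/2$.
Define $\ell_+>0$ in the same way for $(t,t+\ell_+)$.
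By maximality, each of
\[B_-:=[s-\ell_-,s],\qquad B_+:=[t,t+\ell_+]\]
contains an endpoint of $F$ or has $\mu$-measure $\ge\eta\lambda_j/2$.
It remains to show that $\Theta\le K\lambda_j$ for one of them.
We use Claim \ref{clm:good} with $H:=(s-\ell_-,t+\ell_+)$, which has $\mu$-measure $\le2\eta\lambda_j$.

By \eqref{eq:mon},
\begin{equation}\label{eq:left}
\sigma(u,t)\ge\left(\frac\ell{t-u}\right)^3\lambda_j\quad\text{for }u\le s.
\end{equation}
If $\ell_-\le\ell$, then Claim \ref{clm:good} applies to $V=(s-\ell_-,s)$ and $\tau'=t$, so $B_-$ is a block.

Assume $\ell_->\ell$, and put $Q:=(s-\ell/2,t)$.
By \eqref{eq:left} and the equality case of \eqref{eq:int},
\[2\Delta(s-\ell/2,t)\ge\frac\ell2\left(\frac23\right)^6\lambda_j^2>|Q|\left(\frac{\lambda_j}6\right)^2.\]
Hence, by the inequality in \eqref{eq:int}, for every $\tau'\notin\bar Q$ there is $u'\in Q$ with $\sigma(u',\tau')\ge\lambda_j/6$.

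If $\ell_-\le\ell_+$, take $\tau'=t+\ell_-$ and $V=(s-\ell_-,s-\ell/2)$.
For $u\in V$, we have $\tau'-u\le3\ell_-\le3(\tau'-u')$.
Thus $\sigma(u,\tau')\ge c_0\lambda_j$ by \eqref{eq:mon}, and Claim \ref{clm:good} applies to $V$.
By \eqref{eq:left}, it also applies to $(s-\ell/2,s)$ with the reference time $t$.
Hence $\Theta(B_-)\le(2K_{k+1}+2)\lambda_j$ by \eqref{eq:add} and \eqref{eq:free}.

If $\ell_->\ell_+$, put $x:=\max\{\ell,\ell_+\}<\ell_-$, and take $\tau'=s-x$ and $V=(t,t+\ell_+)$.
For $u\in V$, we have $u-\tau'\le3x\le6(u'-\tau')$.
Thus $\sigma(u,\tau')\ge6^{-4}\lambda_j$ by \eqref{eq:mon}, and Claim \ref{clm:good} shows that $B_+$ is a block.
\end{proof}

Let $\Omega_F$ be the closure of the union of all blocks in $\bar F$.
Proceeding from left to right, cut $F$ at
\begin{equation}\label{eq:NF}
N_F\le\frac{4\mu(\Omega_F\cap F)}{\eta\lambda_j}
\end{equation}
points so that each remaining open interval meets $\Omega_F$ in a set of $\mu$-measure $\le\eta\lambda_j/4$.
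Then every block contains a cut point or an endpoint of $F$.
For such a point $g$, the closure of the union of the blocks containing $g$ is empty or a closed interval.
Each of the two parts into which $g$ divides this interval is exhausted by subintervals of blocks, so it has $\Theta\le K\lambda_j$.
Consequently, $\Omega_F$ is a union of at most $2N_F+4$ closed intervals with $\Theta\le K\lambda_j$, and $F\setminus\Omega_F$ has at most $N_F+1$ components.

Define $U_j:=\bigcup_F(F\setminus\Omega_F)$, where $F$ runs over the components of $U_{j-1}$.
By Claim \ref{clm:block}, $U_j$ contains no hidden turn of level $j$.
This completes the construction.

Next, we count the intervals that have been removed.
Let $\mathcal P_j$ be the family of closed intervals obtained above from all components of $U_{j-1}$; it covers $U_{j-1}\setminus U_j$.
Let $n_j$ be the number of components of $U_j$ and put $N_j:=\sum_FN_F$.
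Then
\[\#\mathcal P_j\le2N_j+4n_{j-1},\qquad n_{j-1}\le1+\sum_{1\le i<j}N_i.\]
Since the sets $U_{j-1}\setminus U_j$ are disjoint, \eqref{eq:NF} gives $\sum_jN_j\lambda_j\le4\mu(I)/\eta$.
Using $\sum_{j>i}\lambda_j=\lambda_i$, we obtain
\begin{equation}\label{eq:count}
\sum_{j\ge1}\lambda_j\,\#\mathcal P_j\le4\lambda_0+24\mu(I)/\eta.
\end{equation}

Finally, let $J_i\subset I$ be finitely many disjoint open intervals of positive deviation.
Choose $W_i=[s_i,t_i]\subset J_i$ such that
\[\alpha_i:=\max\{\sigma(s_i,t_i),\sigma(t_i,s_i)\}\ge\theta(J_i)/2.\]
The indices with $\mu(W_i)>\eta\alpha_i/2$ contribute at most $2\mu(I)/\eta$ to $\sum\alpha_i$.
For any other index, choose $j\ge1$ with $\lambda_j<\alpha_i\le2\lambda_j$.
Then $W_i$ is a hidden turn of level $j$, so it is not contained in $U_j$.
We assign it to an interval $P\in\mathcal P_{j'}$ with $j'\le j$ which it meets.
Note that $\alpha_i\le2\lambda_{j'}$.
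Among the $W_i$ assigned to $P$, those contained in $P$ contribute at most $\Theta(P)\le K\lambda_{j'}$.
Each of the others contains an endpoint of $P$, so there are at most two of them.
Therefore, by \eqref{eq:count},
\[\frac12\sum_i\theta(J_i)\le\sum_i\alpha_i\le\frac{2\mu(I)}\eta+(K+4)\left(4\lambda_0+\frac{24\mu(I)}\eta\right).\]
Since $\lambda_0\le\lambda$ and $\mu(I)\le17\lambda$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:turn}]
By Proposition \ref{prop:cut}, the domain $[0,L]$ of $\gamma$ can be cut at $N(n,\delta,1/2)$ points or fewer into intervals of deviation $\le1$.
Apply Proposition \ref{prop:ind} to the restriction of $\gamma$ to each of them, with $S=\emptyset$ and $\lambda=1$.
By \eqref{eq:add}, $\Theta([0,L])\le C(n,\delta)$.

Consider an inscribed broken geodesic with vertices $x_i=\gamma(t_i)$, and put $\theta_i:=\theta([t_{i-1},t_{i+1}])$.
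We claim that
\begin{equation}\label{eq:ext}
\pi-\angle x_{i-1}x_ix_{i+1}\le\pi-\tilde\angle x_{i-1}x_ix_{i+1}\le C\theta_i.
\end{equation}
We may assume $\theta_i\le1$ and, by symmetry, $h:=t_i-t_{i-1}\le t_{i+1}-t_i$.
Then both edges at $x_i$ have length $\ge h/2$, and
\[|x_{i-1}x_i|+|x_ix_{i+1}|-|x_{i-1}x_{i+1}|\le\Delta(t_{i-1},t_{i+1})-\Delta(t_i,t_{i+1})\le\theta_i^2h/2.\]
Thus \eqref{eq:ext} follows from \eqref{eq:obt}.
Summing separately over even and odd $i$, we get $\turn(\gamma)\le2C\,\Theta([0,L])$.
\end{proof}

\begin{rem}\label{rem:corner}
By \eqref{eq:ext}, the bound remains valid with comparison angles in place of angles.
Hence it also bounds the sum of $\pi-\angle(\gamma^-(t),\gamma^+(t))$ over all $t\in(0,L)$.
The same then holds in Theorems \ref{thm:main} and \ref{thm:ext} for curves of length $\le1$.
\end{rem}

\section{Applications}\label{sec:appl}

In this section, we rule out steady subarcs in the situations of Theorems \ref{thm:main} and \ref{thm:ext}.

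Both proofs are by contradiction and use the following conventions.
We are given a sequence of $\delta$-steady quasigeodesics $\gamma:[0,\ell]\to M$ with $\ell\le1$ and $\delta\to0$, where $n$ is fixed but $M$, $\ell$ and the rate $c$ vary.
Thus,
\begin{equation}\label{eq:steady}
|\gamma(s)\gamma(t)|=(1-c)|s-t|+o(c\ell)
\end{equation}
uniformly in $s$ and $t$.
After passing to a subsequence, $c$ converges to some $c_\infty\in[0,1]$.
We then fix a small number $\nu>0$, and consider terms of the sequence for which $\delta$ is sufficiently small.
The constants in $O(\cdot)$ depend only on $n$ and $c_\infty$, while $o(\cdot)$ refers to $\delta\to0$ with $\nu$ fixed.

The first proposition rests on the fact that few points can be seen at almost the same angle from a given direction.
Estimates of this kind are used for extremal subsets in \cite[3.1]{PP1} and \cite[Appendix A]{F2}.

\begin{prop}\label{prop:vol}
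There is $\delta=\delta(n,v)>0$ such that a quasigeodesic as in Theorem \ref{thm:main} has no $\delta$-steady subarc.
\end{prop}

\begin{proof}
Suppose the contrary, and take a sequence of steady subarcs as above.
By the Bishop--Gromov inequality,
\begin{equation}\label{eq:BG}
\vol_nB(\gamma(t),r)\ge vr^n/C\quad\text{for }0\le t\le\ell,\ 0<r\le1.
\end{equation}
Put $z:=\gamma(\ell/2)$, $\xi:=\gamma^+(\ell/2)$ and $h:=\nu^2\ell$.

First, let $c_\infty=1$.
Then $\gamma$ has diameter $o(\ell)$.
If $\nu\ell\le|az|\le\ell$, then \eqref{eq:int} and \eqref{eq:sand} give $\sigma_a(\ell/2)^2=2+O(\nu)$.
Thus some direction from $z$ to $a$ makes the angle $\pi/2+O(\nu)$ with $\xi$.
By Lemma \ref{lem:shell} with $D=\pi$ and by \eqref{eq:log}, the set of such points $a$ has volume $O(\nu)\ell^n$.
Hence $\vol_nB(z,\ell)=O(\nu)\ell^n$, which contradicts \eqref{eq:BG} for small $\nu$.

Next, let $c_\infty<1$.
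Consider the five points
\[b:=\gamma(0),\quad x:=\gamma(\ell/2-h),\quad z,\quad q:=\gamma(3\ell/4),\quad b':=\gamma(\ell).\]
By \eqref{eq:steady} and \eqref{eq:obt}, any three of them have comparison angle $\ge\pi-o(\sqrt c)$ at the middle one.
Let $a\in B:=B(q,\nu\sqrt c\,\ell)$ and $y\in\{x,z\}$.
Applying \eqref{eq:str} to the strainer $(y,b')$ at $q$, we get
\[|by|+|ya|-|ba|\le|by|+|ya|+|ab'|-|bb'|=O(\nu^2c\ell).\]
Hence, by \eqref{eq:obt},
\begin{equation}\label{eq:opp}
\tilde\angle bya\ge\pi-O(\nu\sqrt c).
\end{equation}
Since triangles in $\Sigma_z$ have perimeter $\le2\pi$, the case $y=z$ shows that the directions from $z$ to the points of $B$ form a set of diameter $O(\nu\sqrt c)$.

The case $y=x$ of \eqref{eq:opp}, together with \eqref{eq:four}, gives $\tilde\angle axz=O(\nu\sqrt c)$.
Thus $|ax|-|az|\ge(1-O(\nu^2c))|xz|$ by \eqref{eq:hinge}.
By \eqref{eq:int} and \eqref{eq:steady}, the mean of $\sigma_a^2/2$ is at most $c+O(\nu^2c)$ over $[\ell/2-h,\ell/2]$, and at least $c-o(c)$ over $[\ell/2,\ell/2+h]$.
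Therefore, \eqref{eq:sand} yields
\[\sigma_a(\ell/2)^2=2c\,(1+O(\nu^2)).\]
In other words, some direction from $z$ to $a$ makes the angle $\beta+O(\nu^2\sqrt c)$ with $\xi$, where $\beta=2\arcsin\sqrt{c/2}\ge\sqrt c$.
By Lemma \ref{lem:shell}, these directions form a set of measure $O(\nu)(\nu\sqrt c)^{n-1}$.
Hence $\vol_nB=O(\nu)(\nu\sqrt c\,\ell)^n$ by \eqref{eq:log}.
Again this contradicts \eqref{eq:BG} for small $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The estimate follows from Proposition \ref{prop:vol} and Theorem \ref{thm:turn}.
For the last assertion, rescale the space so that its curvature is $\ge-1$, and cut the curve into finitely many pieces of length $\le1$.
In any inscribed broken geodesic, a cut point lies in $(t_{i-1},t_{i+1})$ for at most two indices $i$.
Hence the total turn is at most the sum of those of the pieces, plus $2\pi$ for each cut.
Inscribed broken geodesics with mesh tending to $0$ give the required approximation.
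\end{proof}

For extremal subsets, we use minimality in place of volume.

\begin{prop}\label{prop:min}
There is $\delta=\delta(n)>0$ such that an intrinsic shortest path of length $\le1$ in an extremal subset $E\subset M$ has no $\delta$-steady subarc.
\end{prop}

\begin{proof}
Suppose the contrary, and take a sequence of steady subarcs as above.
They are intrinsic shortest paths, and they are quasigeodesics by Theorem \ref{thm:lib}.
If $c_\infty=1$, then $\gamma$ has diameter $o(\ell)$, and Lemma \ref{lem:diam} gives $\ell=|\gamma(0)\gamma(\ell)|_E=o(\ell)$.
Hence $c_\infty<1$.

Put $b:=\gamma(0)$ and $\rho(t):=|b\gamma(t)|$, and let $R$ denote the radial curves from $b$.
Apply \eqref{eq:sand} to the reversed curve with $a=b$ and $h=\sqrt\delta\,\ell$.
Together with the definition of steadiness, this gives
\begin{equation}\label{eq:rho}
\rho'=1-c+o(c)
\end{equation}
almost everywhere on $[\ell/5,4\ell/5]$, uniformly.
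Set
\[t_1:=\ell/5,\qquad t_2:=2\ell/5,\qquad t_3:=t_2+\nu\ell,\qquad t_4:=4\ell/5.\]
We join $\gamma(t_1)$ to $\gamma(t_4)$ by a curve in $E$ of length less than $t_4-t_1$.
It consists of three pieces.

The first piece is the radial curve from $\gamma(t_1)$ to $z:=R(\gamma(t_1),\rho(t_2))$.
Its length is at most $\rho(t_2)-\rho(t_1)=(1-c+o(c))(t_2-t_1)$.

Before continuing, we locate $z$.
Put $y:=\gamma(t_2)$.
By \eqref{eq:steady} and \eqref{eq:acu}, $\tilde\angle\gamma(s)b\gamma(t)=o(\sqrt c)$ uniformly for $s,t\in[t_1,t_4]$.
By Theorem \ref{thm:rad}, the Lipschitz curve $R(\gamma(t),\rho(t_2))$, $t_1\le t\le t_2$, joins $z$ to $y$ in $E$ and stays within distance $o(\sqrt c\,\ell)$ of $y$.
Hence Lemma \ref{lem:diam} gives
\[|zy|_E=o(\sqrt c\,\ell).\]
Theorem \ref{thm:rad} and \eqref{eq:hinge} also give $|z\gamma(t_4)|\le\rho(t_4)-\rho(t_2)+o(c\ell)$.
Therefore,
\[\rho(t_2)-o(c\ell)\le|bz|\le\rho(t_2).\]

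For the second piece, take a curve $x:[t_2,t_3]\to E$ from $z$ to $y$ with constant speed $o(\sqrt c)$.
Let $r$ be the affine function with $r(t_2)=|bz|$ and $r(t_3)=\rho(t_3)$.
Its slope is $1-c+o(c)$, which exceeds the speed of $x$.
Thus $r(u)\ge|bx(u)|$, and $R(x(u),r(u))$ is a curve in $E$ from $z$ to $R(y,\rho(t_3))$.
By \eqref{eq:speed}, its speed is at most $1-c+o(c)$.

For the third piece, let $g:[t_3,t_4]\to[t_2,t_4]$ be the increasing affine bijection.
Since $g(u)\le u$, the curve $R(\gamma(g(u)),\rho(u))$ is defined, and it joins $R(y,\rho(t_3))$ to $\gamma(t_4)$ in $E$.
Both $g'$ and $\sinh\rho(u)/\sinh\rho(g(u))$ are $1+O(\nu)$.
By \eqref{eq:speed} and \eqref{eq:rho}, the square of its speed is at most
\[\rho'(u)^2+(1+O(\nu))\bigl(1-\rho'(g(u))^2\bigr)\le1+O(\nu c).\]

The total length of the three pieces is therefore at most
\[(t_4-t_1)-c\ell/5+O(\nu c\ell).\]
For small $\nu$, this contradicts the minimality of $\gamma$.
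\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext} and Corollary \ref{cor:conv}]
The estimate follows from Theorem \ref{thm:lib}, Proposition \ref{prop:min} and Theorem \ref{thm:turn}.
If $M$ has nonnegative curvature, we may rescale it so that $\gamma$ has length $1$, and this does not change the total turn.
Finally, a closed convex set in $\mathbb R^n$ with nonempty interior is an $n$-dimensional Alexandrov space of nonnegative curvature.
Its boundary is extremal, and its shortest paths and angles are the Euclidean ones.
Hence the total turn of a curve on the boundary is its total curvature in $\mathbb R^n$.
\end{proof}

\end{document}
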